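\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\CM}{\mathcal M}
\newcommand{\CU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Simplicity of contactomorphism groups]{A short proof of the simplicity of contactomorphism groups of finite regularity}
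\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M^{2n+1},\alpha)$ be a connected contact manifold, and consider the compactly supported contactomorphisms which, together with their conformal exponents, are of class $C^{r,\delta}$. We give a self-contained proof that the identity component of this group is perfect and simple whenever $r+\delta>1$. This contains Oh's theorem on the class $C^r$, $r\ge n+2$, and has no exceptional exponent. We show that a bounded number of commutators suffices to shrink the norm of a small contactomorphism by any given factor, and conclude by infinite repetition.
\end{abstract}

\keywords{Contactomorphism group, simplicity, conformal exponent, infinite repetition}
\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a connected smooth manifold of dimension $2n+1\ge3$ with a smooth contact form $\alpha$. Let $r\ge1$ be an integer and $0\le\delta\le1$, with the convention $C^{r,0}=C^r$.

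\begin{defn}\label{defn:cont}
A $C^{r,\delta}$ diffeomorphism $f$ of $M$ is a \emph{$C^{r,\delta}$ contactomorphism} if $f^*\alpha=e^{\ell_f}\alpha$ for a $C^{r,\delta}$ function $\ell_f$, the \emph{conformal exponent} of $f$.
\end{defn}

Those with compact support form a group $G=\Cont_c^{(r,\delta)}(M,\alpha)$. The subgroup $G_K$ of elements supported in a compact set $K$ carries the $C^{r,\delta}$ topology of the pairs $(f,\ell_f)$. Paths and singular simplices in $G$ are continuous maps into some $G_K$. We write $G_0$ for the identity component. The classifying space $B\overline G$ is the realization of the singular complex of $G$ modulo right translations.

\subsection{Statement of main results}

The vanishing of $H_1(B\overline G;\Z)$ and the simplicity of $G_0$ are the subject of three earlier papers.
\begin{itemize}
\item Tsuboi \cite{T} treats the class $C^r$ for $1\le r<n+\frac32$.
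\item Rybicki \cite{Ry} treats the class $C^\infty$.
\item Oh \cite{Oh} treats the class $C^r$ for integers $r\ge n+2$, and the H\"older classes other than $(r,\delta)=(n+1,\frac12)$.
\end{itemize}
We prove the following without using any result of these papers.

\begin{thm}\label{thm:main}
If $r+\delta>1$, then $H_1(B\overline{\Cont}{}_c^{(r,\delta)}(M,\alpha);\Z)=0$, and the group $\Cont_c^{(r,\delta)}(M,\alpha)_0$ is perfect and simple.
\end{thm}

The case $\delta=0$ contains \cite[Theorem 1.4]{Oh}:

\begin{cor}
For every integer $r\ge2$ we have $H_1(B\overline{\Cont}{}_c^{r}(M,\alpha);\Z)=0$, and $\Cont_c^r(M,\alpha)_0$ is simple.
\end{cor}

For the two end cases $C^1$ and $C^\infty$ we refer, as \cite{Oh} does, to \cite{T} and \cite{Ry}.

\begin{rem}\label{rem:holder}
For $\delta>0$ we obtain \cite[Theorems 1.6 and 1.7]{Oh}, and also the exponent $(n+1,\frac12)$ left open there, for the H\"older groups of Definition \ref{defn:cont}. These are the groups described by the $C^{r+1,\delta}$ potentials used in the proofs of \cite{Oh}. The definition displayed in \cite[Section 3.2]{Oh} asks only that $\ell_f$ be $C^r$. For $\delta>0$ we make no claim about the larger group given by that reading. For $\delta=0$ the two definitions coincide.
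\end{rem}

\subsection{A substitute for the Mather--Rybicki construction}

The proofs in \cite{Ry,Oh} adapt Mather's method \cite{Ma2,Ma3}. They use Legendrian charts, rolling-up and unfolding operators on a tower of contact cylinders, a homological identity for torus-equivariant maps, and the Schauder--Tychonoff theorem. We need none of these.

Our one goal is Proposition \ref{prop:contraction}: modulo a bounded number of controlled commutators, a small contactomorphism can be made smaller by any prescribed factor. Quadratic errors are harmless for this purpose, so only first order calculations occur. We begin by removing the low frequencies with $n+2$ explicit commutators. Then we cut the map into pieces, conjugate each piece, and multiply the results.
\begin{enumerate}
\item If $s=r+\delta$ is an integer, averaging makes the top derivative small in $L^2$. It is then uniformly small away from cubes of small total volume, and these cubes can be spread out.
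\item If $s$ is not an integer, we cut along thin cones in frequency space and rescale each piece in the way suited to its cone.
\end{enumerate}
We quote only textbook facts: the calculus of H\"older norms, Darboux's theorem, the inverse function and minimax theorems, the inequalities of Poincar\'e and Bernstein, Whitney cubes, and the weak type $(1,1)$ bound for the maximal function. See \cite[Chapters I and VI]{St} for the last two.

\subsection{Discussion and open problems}

\subsubsection{Relationship with earlier work}
Rescaling, cutting and stacking is Mather's idea \cite{Ma2,Ma3}. Let us explain why we need more. The scaling $(q,p,z)\mapsto(Aq,Ap,A^2z)$ multiplies volumes by $A^{2n+2}$. It multiplies a derivative of a Hamiltonian of total order $s+1$, and of order $j$ in $z$, by $A^{1-s-j}$. The product $A^{2n+3-s-j}$ can be made small for all $0\le j\le s+1$ at once only if $s>2n+3$ or $s<n+1$. We have not been able to reconcile this count with the exponent $2(n+2-r)$ in \cite{Oh}.

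Our other ingredients also have precedents. Infinite repetition is used in \cite{Ma1,T}. Lemma \ref{lem:para} is a form of Bony's paraproduct \cite{Bo}; for manifold structures on contactomorphism groups of Sobolev type see \cite{Om,BD}. The identity \eqref{eq:euler} is an infinitesimal counterpart of \cite[Lemma 8.6]{Ry}. Proposition \ref{prop:gap} is a restricted spectral gap in the sense of Boutonnet, Ioana and Salehi Golsefidy \cite{BIS}; we prove it directly, by a $2$-adic variant of the shear argument behind Margulis' expanders \cite{Mar}. Expansion is used to rule out invariant means in \cite{Ro} and to rearrange sets in \cite{GMP}. The truncation in Lemma \ref{lem:whitney} goes back to Calder\'on and Zygmund \cite{CZ}. The passage from perfectness to simplicity is the argument of Epstein and Thurston \cite{E,Ba}.

\subsubsection{Further directions}
Section \ref{sec:integer} uses no relation between $s$ and the dimension. It is therefore natural to try it on Mather's exceptional case, the $C^{m+1}$ diffeomorphisms of an $m$-manifold. We do not pursue this here. Remark \ref{rem:holder} suggests another problem.

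\begin{ques}
Does Theorem \ref{thm:main} hold for all exponents if less regularity is required of $\ell_f$ than of $f$?
\end{ques}

Section \ref{sec:notation} fixes the notation. Part 1 reduces the problem on $\R^{2n+1}$ to the contraction estimate, Part 2 proves that estimate, and Part 3 passes to $M$.

\section{Notations and conventions}\label{sec:notation}

\subsection{Function spaces}
Put $m=2n+1$, $s=r+\delta>1$ and $k=s+1$, and write $C^s=C^{r,\delta}$, $C^k=C^{r+1,\delta}$. If $s$ is an integer, that is $\delta\in\{0,1\}$, let $[u]_s=\|D^su\|_{L^\infty}$. Otherwise let $[u]_s$ be the $\delta$-H\"older constant of $D^ru$. Put $\|u\|_0=\sup|u|$ and $\|u\|_s=\|u\|_0+[u]_s$, and likewise for other exponents.

We write $B_R\subset\R^m$ for the open ball of radius $R$ about $0$. On functions vanishing outside $B_{10}$, the seminorm $[\,\cdot\,]_s$ is equivalent to the norm. For open $\Omega\subset B_{10}$, let $C^s_\Omega$ be the space of $u\in C^s(\R^m)$ whose $r$-jet vanishes outside $\Omega$. Define $C^k_\Omega$ in the same way with $(r+1)$-jets. Fix $\varrho\in C_c^\infty(B_1)$ with integral $1$ and with vanishing moments of orders $1,\dots,r+2$. Let $S_j$ be convolution with $2^{jm}\varrho(2^jx)$.

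\emph{The constants $C,c>0$ depend only on $n,r,\delta$. The small parameter $\eps$ is always chosen last. Constants implied by $O(\cdot)$ may depend on choices made before $\eps$, but not on $\eps$, on the contactomorphism under study, or on $\Omega$.} Errors $O(\eps^2)$ are measured in $C^s$ unless the context says otherwise.

We use the standard inequalities
\begin{equation}\label{eq:leibniz}
\|uv\|_s\le C(\|u\|_0\|v\|_s+\|u\|_s\|v\|_0),
\end{equation}
and $\|u\circ\phi^{\pm1}\|_s\le C\|u\|_s$ for $\|\phi-\id\|_s\le c$.

\subsection{Contactomorphisms of $\R^{2n+1}$}
We use coordinates $(q,p,z)$ and the form $\alpha=dz-p\cdot dq$. Let $\CG$ be the group of $C^s$ contactomorphisms \emph{supported in} $B_{10}$, by which we mean equal to the identity outside it. For $f\in\CG$ put
$$
\hat f=(f-\id,\ \ell_f),\qquad \|f\|=\|\hat f\|_s .
$$
Then
\begin{equation}\label{eq:cocycle}
\widehat{fh}=\hat f\circ h+\hat h,\qquad \widehat{fh^{-1}}=(\hat f-\hat h)\circ h^{-1}.
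\end{equation}
By induction, with constants independent of $N$,
\begin{equation}\label{eq:product}
\|h_N\cdots h_1\|\le C\sum\|h_i\|\qquad\text{if }\sum\|h_i\|\le c.
\end{equation}
For a function $w$ put
$$
Xw=(-w_p,\ w_q+pw_z,\ w-p\cdot w_p,\ w_z).
$$
The first three entries form the contact vector field $Y$ with Hamiltonian $\alpha(Y)=w$. The last one is determined by $\mathcal L_Y\alpha=w_z\alpha$.

Let $\CH\subset\CG$ consist of the time-one maps of smooth contact isotopies with compact support in $B_{10}$. For $g\in\CH$ put
$$
g_*w=(e^{\ell_g}w)\circ g^{-1},\qquad \Ad_g(Y,\ell)=(Dg\cdot Y,\ \ell+d\ell_g(Y))\circ g^{-1},
$$
so that $\Ad_gXw=X(g_*w)$. For fixed $g$ and $\|h\|=O(\eps)$, Taylor's formula gives
\begin{equation}\label{eq:Ad}
\widehat{ghg^{-1}}=(g\circ h-g,\ \ell_h+\ell_g\circ h-\ell_g)\circ g^{-1}=\Ad_g\hat h+O(\eps^2).
\end{equation}

We use the following basic contact transformations:
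\begin{enumerate}
\item the Heisenberg translations $T_y(q,p,z)=(q+q_0,\,p+p_0,\,z+z_0+p_0\cdot q)$, where $y=(q_0,p_0,z_0)$;
\item the scalings $(Aq,\,A'p,\,AA'z)$, where $A,A'>0$;
\item the shears $W_b(q,p,z)=(q+zb,\ p/(1+b\cdot p),\ z)$, where $b\in\R^n$;
\item the lifts, fixing $0$, of the linear symplectic maps of the $(q,p)$-space.
\end{enumerate}
Each comes from a contact isotopy. By cutting off the Hamiltonian, we realize it by an element of $\CH$ near any compact set whose trajectories stay in $B_{10}$. In cases (2)--(4) this applies in particular to the germ at $0$.

\part{Constructions on $\R^{2n+1}$}

\section{Parametrization of small contactomorphisms by potentials}

Let $V=(a,b,e,\ell)$ be a small $C^s$ map with values in $\R^n\times\R^n\times\R\times\R$, and let $f=\id+(a,b,e)$. Then $f^*\alpha-e^\ell\alpha$ equals
\begin{equation}\label{eq:defect}
\DD(V):=d(e-p\cdot a)+a\cdot dp-b\cdot dq-(\exp\ell-1)\alpha-b\cdot da .
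\end{equation}
The last term seems to lose a derivative. Modulo exact forms, it does not.

\begin{lem}\label{lem:para}
There are bilinear maps $\Pi,R:C^s\times C^s_\Omega\to C^s_\Omega$ of norm at most $C$, with values in functions and one-forms respectively, such that $u\,dv=d\Pi(u,v)+R(u,v)$.
\end{lem}

\begin{proof}
Let $\|u\|_s,\|v\|_s\le1$ and $d(x)=\dist(x,\R^m\setminus\Omega)$. Choose smooth $\chi_j$, equal to $0$ where $d\le2^{-j}$ and to $1$ where $d\ge2^{2-j}$, with $|D^i\chi_j|\le C2^{ij}$ for $i\le r+1$. We have $|D^iv|\le Cd^{s-i}$ for $i\le r$. Hence $\|(1-\chi_j)v\|_0\le C2^{-js}$ and $\|(1-\chi_j)v\|_s\le C$.

Define $u_j$ and $v_j\in C_c^\infty(\Omega)$ by $u_0+\dots+u_j=S_ju$ and $v_0+\dots+v_j=S_j(\chi_jv)$, and put $v_{\ge j}=\sum_{i\ge j}v_i$. The usual estimates for mollifiers give
$$
\|v_j\|_t\le C2^{j(t-s)}\quad(t=0,1,s,s+1),\qquad \|v_{\ge j}\|_0\le C2^{-js},\qquad \|v_{\ge j}\|_s\le C,
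$$
and the same for $u$. Set
$$
\Pi=\sum_ju_j\,v_{\ge j},\qquad R=\sum_j\big(u_{\ge j+1}\,dv_j-v_{\ge j}\,du_j\big).
$$
By \eqref{eq:leibniz} the $j$-th terms have norm at most $C2^{j(1-s)}$ in $C^s_\Omega$. As $s>1$, both series converge. Finally $d\Pi+R=\sum_{i,j}u_i\,dv_j=u\,dv$.
\end{proof}

The map $LV=(e-p\cdot a,\ b\cdot dq-a\cdot dp+\ell\alpha)$ is a pointwise linear isomorphism onto the pairs of a function and a one-form, and $LXw=(w,dw)$. Let $V_0=(a_0,b_0,e_0,\ell_0)\in C^s$ and $V\in C^s_\Omega$. In $\DD(V_0+V)-\DD(V_0)$, the last term of \eqref{eq:defect} contributes
$$
-(b_0+b)\cdot da+a_0\cdot db-d(a_0\cdot b).
$$
Applying Lemma \ref{lem:para} to the first two summands, we obtain
\begin{equation}\label{eq:Psi}
\DD(V_0+V)-\DD(V_0)=du-\omega,\qquad (u,\omega)=\Psi_{V_0}(V)\in C^s_\Omega .
\end{equation}
Here $\Psi$ is continuous in $(V_0,V)$ and $\Psi_{V_0}(0)=0$. Moreover $\Psi_{V_0}-L$ has Lipschitz constant at most $C\eps$ where $\|V_0\|_s,\|V\|_s\le\eps$. By the inverse function theorem, for $\|V_0\|_s\le c$ the map $\Psi_{V_0}$ has a local inverse on a ball of radius $c$, and this inverse depends continuously on $V_0$.

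\begin{prop}\label{prop:chart}
Let $f\in\CG$ and $w\in C^k_\Omega$ have norms $O(\eps)$. There is $f\oplus w\in\CG$, continuous in $(f,w)$, with $f\oplus0=f$ and
$$
\widehat{f\oplus w}-\hat f=Xw+O(\eps^2)\in C^s_\Omega .
$$
Conversely, if $\|h\|\le\eps$ and $\hat h\in C^s_\Omega$, then $h=\id\oplus w$ for some $w\in C^k_\Omega$ with $(w,dw)=L\hat h+O(\eps^2)$. We call $w$ the \emph{potential} of $h$ in $\Omega$.
\end{prop}

\begin{proof}
The map $\hat f+\Psi_{\hat f}^{-1}(w,dw)$ is a small zero of $\DD$ by \eqref{eq:Psi}, so it defines a contactomorphism $f\oplus w$. Conversely, $(w,\omega)=\Psi_0(\hat h)$ satisfies $dw=\omega\in C^s_\Omega$, whence $w\in C^k_\Omega$.
\end{proof}

\begin{cor}\label{cor:factor}
Let $f$ have potential $w$ and let $w_i\in C^k_{\Omega_i}$ for $1\le i\le N$, where $N=O(1)$ and all norms are $O(\eps)$. Then $f=h_*h_N\cdots h_1$, where, with $f_i=h_i\cdots h_1$,
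$$
\hat h_i\circ f_{i-1}=Xw_i+O(\eps^2)\in C^s_{\Omega_i},\qquad \|h_*\|\le C\Big\|w-\sum w_i\Big\|_k+O(\eps^2).
$$
\end{cor}

\begin{proof}
Put $f_0=\id$, $f_i=f_{i-1}\oplus w_i$ and $h_*=ff_N^{-1}$, and use \eqref{eq:cocycle}.
\end{proof}

Suppose that $\hat f\in C^s_\Omega$ and $\|f\|\le\eps$. Taking $\Omega_i=\Omega$ and $w_i=w/N$, we \emph{divide $f$ into $N$ parts}: all factors have $\hat h_i\in C^s_\Omega$, and
\begin{equation}\label{eq:divide}
\hat h_i\circ f_{i-1}=\hat f/N+O(\eps^2),\qquad \|h_i\|\le C\eps/N,\qquad \|h_*\|=O(\eps^2).
\end{equation}

\section{Bounded equivalence and infinite repetition}

\begin{defn}\label{defn:equiv}
For elements of norm $O(\eps)$ we write $f\sim f'$ if $f$ is $f'$ times a product of $N$ commutators of the following kind. One entry has norm $O(\eps)$, and the other has norm $O(\eps)$ or lies in a finite set $\Gamma\subset\CH$. All these maps are supported in a compact set $K\subset B_{10}$. The data $N,\Gamma,K$, like the implied constants, must not depend on $f$ or $\eps$.
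\end{defn}

Such a product of commutators has norm $O(\eps)$, so moving it past another element of norm $O(\eps)$ costs one more commutator. Hence $\sim$ is transitive and respects products. In a product of $O(1)$ factors of norm $O(\eps)$, we may therefore permute the factors and conjugate them by elements of a fixed finite subset of $\CH$.

The following will be proved in Part 2.

\begin{prop}[Contraction]\label{prop:contraction}
Let $\theta>0$. For all small $\eps$, every $f$ supported in $B_1$ with $\|f\|\le\eps$ satisfies $f\sim f'$ for some $f'$ supported in $B_1$ with $\|f'\|\le\theta\eps$.
\end{prop}

A \emph{local homomorphism} is a map $\nu$ from a set $\{f\in\CG:\|f\|<\eps_0\}$ to an abelian group, such that $\nu(fh)=\nu(f)+\nu(h)$ whenever all three terms are defined. Any $g\in\CH$ is a product of arbitrarily small elements of $\CH$. So $\nu(gfg^{-1})=\nu(f)$ once $f$ is small enough in terms of $g$.

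\begin{thm}\label{thm:local}
A local homomorphism $\nu$ vanishes on all sufficiently small $f$ supported in $B_1$.
\end{thm}

\begin{proof}
Apply Proposition \ref{prop:contraction} with $\theta=\frac12 4^{-s}$, and let $N,\Gamma,K$ be the resulting data. Choose $\sigma\in\CH$ equal to $(q/2,p/2,z/4)$ on $B_1$, and a ball $D\subset B_1$ whose images $\sigma^l(D)$, $l\ge0$, are disjoint. Choose $\gamma\in\CH$, a scaling followed by a translation, with $\gamma(K)\subset D$.

Consider sequences $\mathbf a=(a_l)_{l\ge0}$ supported in $K$ with $\|a_l\|=O(\theta^l\eps)$, multiplied termwise. Put
$$
\Sigma\mathbf a=\prod_{l\ge0}(\sigma^l\gamma)\,a_l\,(\sigma^l\gamma)^{-1}.
$$
The factors have disjoint supports and norms $O(4^{ls}\theta^l\eps)=O(2^{-l}\eps)$. So $\Sigma\mathbf a\in\CG$ has norm $O(\eps)$, and $\mu=\nu\circ\Sigma$ is additive. For the shifted sequence $\mathbf a^+=(a_{l+1})$ we have $\Sigma\mathbf a=\gamma a_0\gamma^{-1}\cdot\sigma(\Sigma\mathbf a^+)\sigma^{-1}$. Hence
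\begin{equation}\label{eq:shift}
\mu(\mathbf a)=\nu(a_0)+\mu(\mathbf a^+).
\end{equation}
By \eqref{eq:cocycle} and \eqref{eq:product}, the tails $t_l=\cdots a_{l+1}a_l$ converge in $C^s$ and form a sequence $\mathbf t$ of the same kind. As $\mathbf t=\mathbf t^+\mathbf a$, applying \eqref{eq:shift} to $\mathbf t$ gives $\mu(\mathbf a)=\nu(\cdots a_1a_0)$. In particular $\mu(g\mathbf ag^{-1})=\mu(\mathbf a)$ for $g\in\Gamma$. Thus $\mu$ vanishes on the commutators $[\mathbf a,\mathbf b]$ and $[g,\mathbf a]^{\pm1}$.

Now iterate Proposition \ref{prop:contraction} from $f_0=f$, obtaining $f_l\sim f_{l+1}$ with $\|f_l\|\le\theta^l\eps$. After inserting trivial commutators, we may assume that the same elements of $\Gamma$ occur in the same positions for every $l$. Then $\mathbf f$ is $\mathbf f^+$ times finitely many commutators as above. So $\mu(\mathbf f)=\mu(\mathbf f^+)$, and \eqref{eq:shift} gives $\nu(f)=0$.
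\end{proof}

\section{Removing the low frequencies}

From here to the end of Part 2, auxiliary elements of $\CH$ are chosen with support in $B_9$. All maps produced are then supported in $B_9$. \emph{It suffices to prove Proposition \ref{prop:contraction} with $f'$ supported in $B_9$}, since conjugation by one fixed element of $\CH$ taking $B_9$ into $B_1$ costs only a factor $C$.

\begin{lem}\label{lem:low}
Let $\kappa>0$. If $f$ is supported in $B_1$ and $\|f\|\le\eps$, then $f\sim f'$ with $f'$ supported in $B_2$, $\|f'\|\le C\eps$ and $\|\hat f'\|_0\le\kappa\eps$.
\end{lem}

\begin{proof}
Let $w$ be the potential of $f$ in $B_1$, and $u=S_jw$ with $j$ large. Then $\|w-u\|_k\le C\eps$ and $\|w-u\|_1\le C2^{-j}\eps$, while $u$ is $O(\eps)$ in every $C^t$ norm. Consider the identity
\begin{equation}\label{eq:euler}
(n+2)u=\partial_z(zu)+\sum_{i=1}^n\partial_{q_i}(q_iu)+(u-q\cdot u_q-zu_z).
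\end{equation}
It has the form $u=\sum_{i=0}^{n+1}\frac d{dt}\big|_{t=0}(g_i^t)_*u_i$. The flows $g_i^t$ are translations in $z$ and in the $q_i$, and the scaling $(e^tq,p,e^tz)$. The $u_i$ are the functions $zu$, $q_iu$ and $u$, divided by $n+2$. Fix $t>0$, depending on $j$ but not on $f$, so small that
$$
u'=t^{-1}\sum_i\big((g_i^t)_*u_i-u_i\big)\qquad\text{satisfies}\qquad\|u-u'\|_k\le2^{-j}\eps .
$$
Let $a_i$ be the time-one map of the Hamiltonian $u_i/t$, and $h=\prod_i[g_i^t,a_i]$. For small $t$ this is supported in $B_2$. We have $\hat a_i=Xu_i/t+O(\eps^2)$. Since $u_i$ is $O(\eps)$ in every norm, the compositions in \eqref{eq:cocycle} contribute only $O(\eps^2)$, and \eqref{eq:Ad} gives $\hat h=Xu'+O(\eps^2)$. So $f'=fh^{-1}$ satisfies $\hat f'\circ h=X(w-u')+O(\eps^2)$. It has the required properties if $j$ is large.
\end{proof}

\part{The contraction estimate}

\section{An averaging operator of small essential norm}

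\begin{prop}[Compare with \cite{BIS}]\label{prop:gap}
Let $\eta>0$. There is a finite family $\Gamma$ in $\CH$, as $C^\infty$-close to the identity as we wish, such that the operator
$$
P:L^2(B_6)\to L^2(\R^m),\qquad PF=\avg_{g\in\Gamma}F\circ g^{-1},
$$
is within $\eta$ of a compact operator.
\end{prop}

\begin{proof}
Let $N$ be a large power of $2$ and $I=N^{-2}\{0,\dots,N-1\}$. Put $U_a=T_{(0,ae_1,0)}$, where $e_1=(1,0,\dots,0)\in\R^n$. Define operators of norm at most $C$ on $L^2(\R^m)$ by
$$
\mathbf UF=\avg_{a\in I}F\circ U_a,\qquad \mathbf WF=1_{\{|p|<8\}}\avg_{b\in I^n}F\circ W_b .
$$
Let $\mathbf T$ be the average of the translations of $(q,z)$ by the vectors of $N^{-5}\{0,\dots,N^4-1\}^{n+1}$. We first study $P_1=\mathbf{UTW}$.

Take the Fourier transform in $(q,z)$ only, with characters $e^{2\pi i(\xi\cdot q+\tau z)}$, and use the maximum norm on frequencies. Composition with $U_a$ moves the frequency $(\xi,\tau)$ to $(\xi+a\tau e_1,\tau)$. Composition with $W_b$ moves it to $(\xi,\tau+b\cdot\xi)$. The operator $\mathbf T$ is a multiplier. By summing a geometric series, its modulus is at most $1/N$ at distance more than $N^2$ from the lattice $N^5\Z^{n+1}$.

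Let $v$ be the $2$-adic valuation, and $v(\xi)=\min_jv(\xi_j)$. Split the nonzero lattice points into
$$
\Lambda_1=\{v(\tau)\le v(\xi)\},\qquad \Lambda_2=\{v(\tau)>v(\xi)\}.
$$
Distinct $a,a'\in I$ satisfy $v(a-a')<0$. This has two consequences.
\begin{enumerate}
\item The $N$ images of $\Lambda_1$ under $(\xi,\tau)\mapsto(\xi+a\tau e_1,\tau)$ are disjoint. Indeed, two points of $\Lambda_1$ with the same $\tau$ have $v(\xi_1-\xi_1')\ge v(\tau)>v((a-a')\tau)$.
\item A point lies in at most a fraction $1/N$ of the images of $\Lambda_2$ under $(\xi,\tau)\mapsto(\xi,\tau-b\cdot\xi)$. Indeed, choose $j$ with $v(\xi_j)=v(\xi)$. Two points of $\Lambda_2$ with this $\xi$ have $v(\tau-\tau')>v(\xi_j)$, so the other entries of $b$ determine $b_j$.
\end{enumerate}
Let $Z_0,Z_1,Z_2$ be the $N^2$-neighborhoods of $\{0\},\Lambda_1,\Lambda_2$. The images in (1) and (2) lie in $N^3\Z^{n+1}$, and the shears are $2$-Lipschitz. So (1) and (2) hold also for $Z_1$ and $Z_2$. Write $\mathbf 1_i$ for the Fourier projection onto $Z_i$. By orthogonality, (1) gives $\|\mathbf U\mathbf 1_1\|\le N^{-1/2}$. By convexity of the squared norm and Plancherel's theorem, (2) gives $\|\mathbf 1_2\mathbf W\|\le CN^{-1/2}$. As $\mathbf T$ commutes with the projections,
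$$
\|P_1-\mathbf{UT}\mathbf 1_0\mathbf W\|\le CN^{-1/2}.
$$
Let $Q_1$ be a smooth compactly supported multiplier in $(\xi,\tau)$, with values in $[0,1]$ and equal to $1$ on $2Z_0$. It follows that $P_1$ is within $CN^{-1/2}$ of both $Q_1P_1$ and $P_1Q_1$.

It remains to treat the variable $p$. Let $P_2,Q_2$ be the conjugates of $P_1,Q_1$ by the Legendre transformation $(q,p,z)\mapsto(p,-q,z-q\cdot p)$, which preserves $\alpha$. Then
$$
\|P_2P_1-P_2Q_2Q_1P_1\|\le CN^{-1/2}.
$$
The operator $Q_1$ integrates the translations $T_{(q_0,0,z_0)}$ against an $L^1$ density, and $Q_2$ does the same with the $T_{(0,p_0,z_0)}$. Hence $Q_2Q_1F=\int\psi(y)\,F\circ T_y\,dy$ for some $\psi\in L^1(\R^m)$. On functions supported in a fixed bounded set this operator is compact, because it is Hilbert--Schmidt for the dense set of $\psi\in C_c^0$. So $P_2Q_2Q_1P_1$ is compact on $L^2(B_6)$.

Finally, all the maps occurring in the six averages that make up $P_2P_1$ are generated by Hamiltonians tending to $0$ in $C^\infty(B_9)$ as $N\to\infty$. For $F\in L^2(B_6)$ and large $N$, all supports therefore stay in $B_7$. So we may drop the indicator functions and cut off the Hamiltonians between $B_8$ and $B_9$. Thus $P=P_2P_1$ has the required form.
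\end{proof}

\begin{cor}\label{cor:gap}
Let $s$ be an integer and $0<\eta<1$. There are $\kappa>0$ and a finite family $\Gamma$ of $2$-bi-Lipschitz elements of $\CH$ with the following properties, where $V\in C^s_{B_6}$.
\begin{enumerate}
\item $\|D^s\Ad_gV-(D^sV)\circ g^{-1}\|_{L^\infty}\le\eta\|V\|_s$ for all $g\in\Gamma$.
\item If $\|V\|_s\le1$ and $\|V\|_0\le\kappa$, then $\|PD^sV\|_{L^2}\le C\eta$.
\item If $E\subset B_6$ has measure $|E|\le\kappa$, then $\big|\bigcup_{g\in\Gamma}gE\big|\ge c\eta^{-2}|E|$.
\end{enumerate}
\end{cor}

\begin{proof}
Statement (1) holds when $\Gamma$ is close enough to the identity. The functions $D^sV$ in (2) and $|E|^{-1/2}1_E$ in (3) are bounded in $L^2$ and tend weakly to $0$ as $\kappa\to0$. A compact operator turns this into norm convergence. For small $\kappa$ we get (2), and also $\|P1_E\|_{L^2}\le2\eta|E|^{1/2}$. Since $P1_E$ vanishes outside $\bigcup gE$ and has integral at least $c|E|$, the Cauchy--Schwarz inequality gives (3).
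\end{proof}

\section{Contraction for integer exponents}\label{sec:integer}

In this section $s$ is an integer. We write $\CM$ for the uncentered Hardy--Littlewood maximal operator. It satisfies $|\{\CM\mu>t\}|\le C\mu(\R^m)/t$ for every finite positive measure $\mu$.

\subsection{Making the top derivative small in $L^2$}

\begin{lem}\label{lem:L2}
Let $\eta_0>0$. If $f$ is supported in $B_1$ and $\|f\|\le\eps$, then $f\sim f'$ with $f'$ supported in $B_3$, $\|f'\|\le C\eps$ and $\|D^s\hat f'\|_{L^2}\le\eta_0\eps$.
\end{lem}

\begin{proof}
Take $\Gamma$ from Corollary \ref{cor:gap} for a small $\eta$, with $g(B_2)\subset B_3$ for all $g\in\Gamma$, and fix $N\ge1/\eta$. Apply Lemma \ref{lem:low} and divide the result into $N$ parts $h_i$, supported in $B_2$. If the parameter in Lemma \ref{lem:low} is small enough, then \eqref{eq:divide} and Corollary \ref{cor:gap} (2) give $\|PD^s\hat h_i\|_{L^2}\le C\eta\eps/N$.

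Put $F_0=\id$ and $F_i=g_ih_ig_i^{-1}F_{i-1}$, where the $g_i\in\Gamma$ are to be chosen in turn. Whatever the choices, $\|F_i\|\le C\eps$ by \eqref{eq:product}. By \eqref{eq:cocycle}, \eqref{eq:Ad} and Corollary \ref{cor:gap} (1), the increment $Y_i=D^s\hat F_i-D^s\hat F_{i-1}$ satisfies
$$
\|Y_i-(D^s\hat h_i)\circ g_i^{-1}\circ F_{i-1}\|_{L^\infty}\le C\eta\eps/N .
$$
So $\|Y_i\|_{L^2}\le C\eps/N$, and the average of $Y_i$ over $g_i\in\Gamma$ has $L^2$ norm at most $C\eta\eps/N$. Expanding the square and averaging, we find a $g_i$ with
$$
\|D^s\hat F_i\|_{L^2}^2\le\|D^s\hat F_{i-1}\|_{L^2}^2+C\eta\eps^2/N+C\eps^2/N^2 .
$$
Hence $\|D^s\hat F_N\|_{L^2}^2\le C\eta\eps^2$, and we take $f'=h_*F_N$.
\end{proof}

\subsection{Truncation}

Call $h$ \emph{$v$-sparse} if $\hat h\in C^s_\Omega$, where $\Omega\subset B_4$ has measure at most $v$ and is the image of a disjoint union of open cubes under a $2$-bi-Lipschitz homeomorphism of $\R^m$.

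\begin{lem}\label{lem:whitney}
Given $\theta,v>0$, there is $\eta_0>0$ with the following property. Let $f$ be supported in $B_3$, with $\|f\|\le\eps$ and $\|D^s\hat f\|_{L^2}\le\eta_0\eps$. Then $f=h_*h_N\cdots h_1$, where $N\le C$, $\|h_*\|\le C\theta\eps$, and each $h_i$ is $v$-sparse with $\|h_i\|\le C\eps$.
\end{lem}

\begin{proof}
Let $w$ be the potential of $f$ in $B_3$. By Proposition \ref{prop:chart} and Poincar\'e's inequality, $\|w\|_k\le C\eps$ and $\|D^kw\|_{L^1}\le C\eta_0\eps$. For small $\eta_0$, the open set $\Omega=\{\CM|D^kw|>\theta\eps\}$ lies in $B_4$ and has measure at most $2^{-m}v$.

Take a Whitney covering of $\Omega$ by open cubes $Q$. The diameter of $Q$ and its distance to $\R^m\setminus\Omega$ are comparable to $2^{-j(Q)}$, and each cube meets at most $C$ others. There is a subordinate partition of unity with $|D^i\chi_Q|\le C2^{ij(Q)}$ for $i\le k$. Put
$$
w_Q=\chi_Q\,(w-S_{j(Q)}w).
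$$
Taylor's formula gives $|D^i(w-S_jw)|\le C2^{j(i-k)}\eps$ for $i\le k$, so $\|w_Q\|_k\le C\eps$. If $\delta=0$, the continuity of $D^kw$ gives in addition $\|w_Q\|_k\to0$ as $j(Q)\to\infty$. Split the cubes into $N\le C$ families of disjoint cubes, with unions $\Omega_i$, and let $w_i$ be the sum of the $w_Q$ over the $i$-th family. For either value of $\delta$ we get $w_i\in C^k_{\Omega_i}$ and $\|w_i\|_k\le C\eps$.

We claim that $w_*=w-\sum w_i$ satisfies $|D^kw_*|\le C\theta\eps$. Almost everywhere outside $\Omega$ we have $|D^kw_*|=|D^kw|\le\theta\eps$. On a cube $Q$, with $j=j(Q)$,
$$
w_*=S_jw+\sum_{Q'\cap Q\ne\emptyset}\chi_{Q'}\,(S_{j(Q')}-S_j)w .
$$
These convolutions only involve $w$ on a ball of radius $C2^{-j}$, which we may take to meet $\R^m\setminus\Omega$. The mean of $|D^kw|$ over this ball is at most $\theta\eps$, so $|D^kS_jw|\le C\theta\eps$ on $Q$. By Poincar\'e's inequality, $w$ differs from a polynomial of degree less than $k$ by at most $C2^{-jk}\theta\eps$ in the mean over the ball. Since $S_{j(Q')}-S_j$ annihilates this polynomial, $|D^i(S_{j(Q')}-S_j)w|\le C2^{j(i-k)}\theta\eps$ on $Q$ for $i\le k$. The claim follows by Leibniz' rule.

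Now apply Corollary \ref{cor:factor}. It gives $\hat h_i\in C^s_{f_{i-1}(\Omega_i)}$, where $f_{i-1}$ is $2$-bi-Lipschitz and preserves $B_4$. So $h_i$ is $v$-sparse.
\end{proof}

\subsection{Spreading a sparse contactomorphism}

\begin{lem}\label{lem:sparse}
Given $\theta>0$, there is $v>0$ such that every $v$-sparse $f$ with $\|f\|\le\eps$ satisfies $f\sim f'$ with $\|f'\|\le\theta\eps$.
\end{lem}

\begin{proof}
Take $\Gamma$ and a small $\kappa$ from Corollary \ref{cor:gap}, for a small $\eta$, and put $v=\kappa/2$. Let $Q$ range over the components of the set $\Omega$ associated with $f$.

\emph{Step 1: there are probability vectors $\pi_Q$ on $\Gamma$ such that}
\begin{equation}\label{eq:hall}
\sum_{Q}\sum_{g\in\Gamma}\pi_Q(g)\,1_{gQ}\le C\eta^2\quad\text{\emph{everywhere}.}
\end{equation}
By compactness we may assume that there are finitely many $Q$. By the minimax theorem it then suffices to show, for every probability measure $\mu$ on $\R^m$, that
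$$
A:=\sum_QA_Q\le C\eta^2,\qquad\text{where } A_Q=\min_{g\in\Gamma}\mu(gQ).
$$
Assume $A>0$. Choose a dyadic cube $Q'\subset Q$ of diameter comparable to that of $Q$, and put $\rho=\sum A_Q|Q'|^{-1}1_{Q'}$ and $t=A/\kappa$. Let $E$ be the union of the maximal dyadic cubes $D$ on which the mean of $\rho$ exceeds $t$. Then $|E|\le\kappa$, and so $E\subset B_6$. Outside $E$ we have $\rho\le t$ almost everywhere, so the integral of $\rho$ there is at most $t|\Omega|\le A/2$. The mean of $\rho$ on each $D$ is at most $2^mt$. Therefore $|E|\ge2^{-m-1}\kappa$.

Since $\rho$ is constant on $Q'$, maximality shows that any $Q'$ meeting $D$ lies in $D$. Hence for every $g\in\Gamma$,
$$
t|D|<\sum_{Q'\subset D}A_Q\le\mu\Big(g\bigcup_{Q'\subset D}Q\Big).
$$
The set on the right lies, together with $gD$, in a ball of volume $C|D|$. Thus $\CM\mu>ct$ on $\bigcup_ggE$. Corollary \ref{cor:gap} (3) and the weak type bound give
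$$
c\eta^{-2}\kappa\le\Big|\bigcup_ggE\Big|\le C/t=C\kappa/A,
$$
which proves \eqref{eq:hall}.

\emph{Step 2: rounding and coloring.} Fix $N\ge|\Gamma|/\eta^2$. For each $Q$ choose $g_{Q,1},\dots,g_{Q,N}\in\Gamma$ so that each $g$ occurs at most $N\pi_Q(g)+1$ times. For fixed $g$ the sets $gQ$ are disjoint. So by \eqref{eq:hall}, the family of sets $g_{Q,i}Q$, indexed by the pairs $(Q,i)$, covers each point at most $C\eta^2N$ times.

Consider a member of this family, of diameter $d$. Any member of diameter at least $d$ which meets it fills a volume at least $cd^m$ of its $d$-neighborhood, being a $4$-bi-Lipschitz image of a cube. So there are at most $C\eta^2N$ such members. Only finitely many members exceed any given diameter. We can therefore color the pairs $(Q,i)$ greedily, in order of decreasing diameter, with at most $C\eta^2N$ colors, so that members of the same color are disjoint.

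\emph{Step 3: rearranging.} Divide $f$ into $N$ parts, with $\hat h_i\in C^s_\Omega$ and $\|h_i\|\le C\eps/N$. For $g\in\Gamma$ and a color $j$, let $\Omega_{igj}$ be the union of those $Q$ for which $g_{Q,i}=g$ and $(Q,i)$ has color $j$. Let $h_{igj}$ equal $h_i$ on $\Omega_{igj}$ and the identity elsewhere. Since the $r$-jet of $\hat h_i$ vanishes outside $\Omega$, this is a contactomorphism with $\hat h_{igj}\in C^s_{\Omega_{igj}}$ and $\|h_{igj}\|\le C\eps/N$. We have $h_i=\prod_{g,j}h_{igj}$, and the number of factors is bounded independently of $f$. Hence
$$
f\sim f':=h_*\prod_jF_j,\qquad F_j=\prod_{i,g}g\,h_{igj}\,g^{-1}.
$$
The factors of $F_j$ are supported in the disjoint open sets $g\Omega_{igj}$. So $\|D^s\hat F_j\|_{L^\infty}$ is the maximum of the corresponding norms of the factors, which is at most $C\eps/N$ by \eqref{eq:Ad} and Corollary \ref{cor:gap} (1). By \eqref{eq:product}, $\|f'\|\le C\eta^2\eps$.
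\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:contraction} for integer $s$]
Given $\theta$, choose $v$ by Lemma \ref{lem:sparse} and then $\eta_0$ by Lemma \ref{lem:whitney}. Apply Lemma \ref{lem:L2}, then Lemma \ref{lem:whitney}, and then Lemma \ref{lem:sparse} to each sparse factor, replacing $\eps$ by $C\eps$ as needed. We obtain $f\sim f'$ with $\|f'\|\le C\theta\eps$. This suffices, as $\theta$ is arbitrary.
\end{proof}

\section{Contraction for non-integer exponents}

In this section $0<\delta<1$. We now take the Fourier transform in all variables, with $\zeta=(\xi,\pi,\tau)$ dual to $(q,p,z)$. Fix $\varphi\in C_c^\infty(\R^m\setminus0)$ with $\sum_{l\in\Z}\varphi(2^{-l}\zeta)=1$ for $\zeta\ne0$.

\subsection{Decomposition into cones}

Let $\psi\in C_c^\infty(\R^m)$ and let $g\in\CH$ fix the origin. Put
$$
\Lambda=Dg(0),\qquad \lambda=e^{\ell_g(0)},\qquad \beta=\max_{\zeta\in\supp\psi}|(\Lambda^{T})^{-1}\zeta|,
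$$
so that $\det\Lambda=\lambda^{n+1}$. The \emph{cost} of $(\psi,g)$ is $\lambda^{n+2}\beta^k\|\check\psi\|_{L^1}$. Note that $\|\check\psi\|_{L^1}$ is unchanged by linear changes of the variable $\zeta$.

\begin{lem}\label{lem:cones}
For every $\eta>0$ there are finitely many pairs $(\varphi_j,g_j)$ of total cost at most $\eta$, with $\varphi=\sum\varphi_j$ and $\supp\varphi_j\subset\supp\varphi$.
\end{lem}

\begin{proof}
Let $\chi_0\in C_c^\infty(\R^{2n})$ equal $1$ near $0$. Pair $\varphi\cdot\chi_0(A\xi,A\pi)$ with the scaling $(Aq,Ap,A^2z)$. Here $\lambda=A^2$ and $\beta\le CA^{-2}$, so the cost is at most $CA^{2(n+2-k)}$. As $k\ne n+2$, this is less than $\eta/2$ for a suitable $A>0$, large or small.

The rest of $\varphi$ vanishes near the $\tau$-axis. By a partition of unity and linear symplectic maps, it suffices to decompose, at arbitrarily small cost, a function $\psi$ with $\xi_1\ne0$ on its support. Take $\chi\in C_c^\infty(\R)$ with $\sum_{i\in\Z}\chi(x-i)=1$, and a small $t>0$. For $a=(a_0,\dots,a_n)\in t\Z^{n+1}$, let $S_a$ be the symmetric matrix with first row and column $(a_1,\dots,a_n)$ and zeros elsewhere. Put
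$$
\pi'=\frac{\pi-S_a\xi}{t},\qquad\tau'=\frac{\tau-a_0\xi_1}{t},\qquad
\psi_a=\psi\cdot\chi\Big(\frac{\tau'}{\xi_1}\Big)\prod_{i=1}^n\chi\Big(\frac{\pi'_i}{\xi_1}\Big).
$$
Summing first over $a_1$ shows that $\sum_a\psi_a=\psi$. Only bounded $a$ contribute, so there are $O(t^{-n-1})$ nonzero terms. As functions of $(\xi,\pi',\tau')$, they form a bounded family in $C_c^\infty$, uniformly in $t$.

A composition $g_a$ of the basic transformations (2)--(4) has derivative
$$
\Lambda(q,p,z)=(q+S_ap+a_0ze_1,\ tp,\ tz)
$$
at the origin. For this map $\lambda=t$ and $(\Lambda^T)^{-1}\zeta=(\xi,\pi',\tau')$. So each pair $(\psi_a,g_a)$ costs $O(t^{n+2})$, and the total is $O(t)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:contraction} for non-integer $s$}

Fix $\eta>0$ and the pairs of Lemma \ref{lem:cones}. By Lemma \ref{lem:low} we may assume that $f$ has a potential $w\in C^k_{B_2}$ with $\|w\|_k\le C\eps$ and $\|w\|_0\le C\kappa\eps$. Call a term \emph{negligible} if it is $O(\|w\|_{k-\delta/2})$, with a constant independent of $\kappa$. By interpolation, such terms are an arbitrarily small multiple of $\eps$ when $\kappa$ is small. We choose $\kappa$ at the end of Step 2.

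\emph{Step 1: functions on a small ball.} Put $P_ju=\sum_{l\ge0}\varphi_j(2^{-l}D)u$. Inserting a fixed multiplier in $C_c^\infty(\R^m\setminus0)$ equal to $1$ on $\supp\varphi$, we see that the $l$-th term is bounded by $C\|\check\varphi_j\|_{L^1}2^{-lk}[u]_k$. After composition with $\Lambda_j^{-1}$, its spectrum lies in the ball of radius $\beta_j2^l$. Apply Bernstein's inequality to its derivatives of orders $r+1$ and $r+2$, and sum over $l$. Since $r+1<k<r+2$, this gives
$$
[(P_ju)\circ\Lambda_j^{-1}]_k\le C\beta_j^k\|\check\varphi_j\|_{L^1}[u]_k .
$$
The remainder $u-\sum P_ju$ has $C^k$ norm at most $C\|u\|_0$. We add it to $P_1u$, so that now $\sum P_ju=u$.

Let $u$ be supported in $B_\rho$, and let $\chi\in C_c^\infty(B_{2\rho})$ take values in $[0,1]$ and equal $1$ on $B_\rho$. Then $u=\sum\chi P_ju$. Fix $\rho$ so small that $K_j=g_j(B_{3\rho})$ lies in $B_1$ and has volume at most $C\lambda_j^{n+1}\rho^m$, and that $|g_{j*}\chi|\le2\lambda_j$ and $|D(\Lambda_jg_j^{-1})|\le2$ on $K_j$. The Leibniz and chain rules give
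$$
[g_{j*}(\chi P_ju)]_k\le C\lambda_j\beta_j^k\|\check\varphi_j\|_{L^1}[u]_k+O(\|u\|_{k-\delta/2}).
$$
By the definition of the cost,
\begin{equation}\label{eq:ball}
\sum_j|K_j|\,\|g_{j*}(\chi P_ju)\|_k\le C\eta\rho^m[u]_k+O(\|u\|_{k-\delta/2}).
\end{equation}

\emph{Step 2: localization.} Use a partition of unity to split $w$ into at most $C\rho^{-m}$ pieces, each carried into $B_\rho$ by some $T_y^{-1}$ with $y\in B_2$. These affine maps and their inverses have derivatives bounded by $C$. So each translated piece $u$ satisfies $[u]_k\le C\eps$, up to a negligible term. Decompose it as in Step 1, translate back, and sum \eqref{eq:ball} over the pieces. For small $\kappa$ we obtain a finite decomposition $w=\sum_iw_i$ in $C^k_{B_3}$ such that
$$
\supp\gamma_{i*}w_i\subset K_i'\subset K_i\subset B_1,\qquad \sum_i|K_i|\,\|\gamma_{i*}w_i\|_k\le C\eta\eps .
$$
Here the maps $\gamma_i\in\CH$, the compact sets $K_i'$ and the smoothly bounded open sets $K_i$ are independent of $f$.

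\emph{Step 3: spreading.} For each $x$, the diffeomorphism $y\mapsto T_y^{-1}x$ preserves volume. Let $Y$ be the set of points of a sufficiently fine grid in $B_1$. Then, for every $x$ and $i$, at most a fraction $C|K_i|$ of the $y\in Y$ satisfy $x\in T_yK_i$.

Apply Corollary \ref{cor:factor} to $w=\sum_i\sum_{y\in Y}w_i/|Y|$, and conjugate the factor indexed by $(i,y)$ by $T_y\gamma_i$. By \eqref{eq:cocycle} and \eqref{eq:Ad}, we obtain $f\sim f'$ with
$$
\hat f'=\frac1{|Y|}\sum_{i,y}X(T_{y*}\gamma_{i*}w_i)\circ\phi_{i,y}+O(\eps^2),\qquad\|\phi_{i,y}-\id\|_s=O(\eps).
$$
The summand indexed by $(i,y)$ is supported in $T_yK_i$ and has norm at most $C\|\gamma_{i*}w_i\|_k$. A H\"older quotient at two points involves only the summands whose support contains one of them. Hence
$$
\|f'\|\le C\sum_i|K_i|\,\|\gamma_{i*}w_i\|_k+O(\eps^2)\le C\eta\eps .
$$
This completes the proof of Proposition \ref{prop:contraction}, and with it that of Theorem \ref{thm:local}. \qed

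\part{Proof of the main theorem}

\section{Fragmentation}

By Darboux's theorem and scaling, each point of $M$ is the center of a chart $B_{11}$ in which $\alpha$ is a constant multiple of the standard form. Such a chart embeds $\CG$ in $G$. Small elements of $\CG$ lie in $G_0$ by Proposition \ref{prop:chart}.

\begin{lem}[Compare with Lemma 1.3 of \cite{Oh}]\label{lem:frag}
For compact $K\subset M$ there are finitely many such charts, and a neighborhood $\CU_K$ of the identity in $G_K$, with the following properties.
\begin{enumerate}
\item $\CU_K$ can be contracted to the identity within $G$.
\item Every $f\in\CU_K$ is a product $h_1\cdots h_N$, where $h_i$ is supported in the ball $B_1$ of the $i$-th chart and $\|h_i\|\to0$ as $f\to\id$.
\end{enumerate}
\end{lem}

\begin{proof}
Say that $f$ is \emph{trivial} on a closed set $Z$ if $(f,\ell_f)$ and $(\id,0)$ have the same $r$-jet on $Z$. Fix a chart and $Z$. We deform each small $f$ that is trivial on $Z$ into a map $f'$ that is trivial on $Z\cup\overline B_{1/4}$. The deformation will be continuous in $f$, fix the identity, and change nothing outside $B_{1/2}$.

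Let $W=(a,b,e,\ell)$ be $\hat f$, computed in the chart and multiplied by a fixed cut-off function equal to $1$ on $B_1$. Then $\DD(W)=0$ on $B_1$. Let $\chi$ be smooth, equal to $0$ near $\overline B_{1/4}$ and to $1$ near $\R^m\setminus B_{1/2}$. By \eqref{eq:defect},
$$
\DD(\chi W)-\chi\DD(W)=(e-p\cdot a-\chi a\cdot b)\,d\chi-\big(\exp(\chi\ell)-1-\chi(\exp\ell-1)\big)\alpha+b'\cdot da,
$$
where $b'=\chi(1-\chi)b$. Put $\Omega=B_{1/2}\setminus(\overline B_{1/4}\cup Z)$. The first two terms lie in $C^s_\Omega$, and so does $b'$. Write $b'\cdot da=d(a\cdot b')-a\cdot db'$ and apply Lemma \ref{lem:para}. The right hand side becomes $du-\omega$, with $(u,\omega)\in C^s_\Omega$ small and continuous in $f$. By \eqref{eq:Psi},
$$
W'=\chi W+\Psi_{\chi W}^{-1}(-u,-\omega)
$$
satisfies $\DD(W')=0$ on $B_1$. It equals $W$ outside $B_{1/2}$, and defines the required $f'$. Now use \eqref{eq:Psi} with $\Omega=B_{1/2}$. It gives $\Psi_W(W'-W)=(w,dw)$ for some $w$, and the deformation is $W+\Psi_W^{-1}(tw,t\,dw)$, $0\le t\le1$.

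Cover $K$ by the balls $B_{1/4}$ of $N$ charts. Starting from $f_0=f$ and $Z=\overline{M\setminus K}$, apply this construction in each chart in turn. We obtain $f_1,\dots,f_N=\id$, which proves (1). For (2) take $h_i=f_{i-1}f_i^{-1}$, which is supported in $f_i(B_{1/2})\subset B_1$.
\end{proof}

\section{Wrap-up of the proof of Theorem \ref{thm:main}}

\subsection{Vanishing of $H_1$}
The group $H_1(B\overline G;\Z)$ is generated by the classes of paths in $G$. These classes are additive under concatenation, and invariant under right translation and under homotopy with fixed ends.

In a chart, write a small $h\in\CG$ as $\id\oplus w$ with $\Omega=B_{10}$. Let $\nu(h)$ be the class of the path $\gamma_h(t)=\id\oplus tw$. The loop formed by $\gamma_h$, $\gamma_f\cdot h$ and $\gamma_{fh}$ is contractible by Lemma \ref{lem:frag} (1). So $\nu$ is a local homomorphism. By Theorem \ref{thm:local}, it vanishes on small elements supported in $B_1$.

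By subdivision and right translation, it suffices to consider a path from $\id$ to $f$ within an arbitrarily small neighborhood of the identity in some $G_K$. Write $f=h_1\cdots h_N$ as in Lemma \ref{lem:frag} (2). By part (1) of that lemma, for a larger compact set, the path is homotopic to a concatenation of right translates of the $\gamma_{h_i}$. Its class is therefore zero.

\subsection{Perfectness}
In a chart, apply Theorem \ref{thm:local} to the abelianization map of $\CG\cap G_0$. It shows that every small $h$ supported in $B_1$ is a product of commutators of elements of $G_0$ supported in $B_{10}$. By Lemma \ref{lem:frag} (2), such elements $h$, taken over all charts, generate $G_0$. Hence $G_0$ is perfect.

\subsection{Simplicity}
Let $H$ be a normal subgroup of $G_0$ containing some $f\ne\id$. Choose a nonempty open set $U$ with $f(U)\cap U=\emptyset$. If $a,b\in G_0$ are supported in $U$, then $fa^{-1}f^{-1}$ commutes with both, and so
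$$
[a,b]=[[a,f],b]\in H .
$$
The ball $B_{10}$ of any chart can be carried into $U$ by a smooth element of $G_0$: shrink it by a scaling, and use that contact isotopies act transitively on the connected manifold $M$. By normality, $H$ contains all commutators of elements of $G_0$ supported in $B_{10}$. It therefore contains the generators $h$ above, and $H=G_0$. \qed

\end{document}
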